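\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[linktocpage]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\cx{\mathbb C}
\def\P{\mathbb P}\def\T{\mathbb T}\def\HH{\mathbb H}
\def\O{\mathcal O}\def\X{\mathcal X}
\def\Si{\Sigma}\def\al{\alpha}\def\ep{\varepsilon}\def\la{\lambda}
\def\g{\mathfrak g}\def\s{\mathfrak s}\def\q{\mathfrak q}\def\dd{\mathsf d}
\def\ov{\overline}\def\del{\overline\partial}
\def\vir{\mathrm{vir}}\def\sm{\mathrm{sm}}\def\tw{\mathrm{tw}}
\def\Hom{\mathrm{Hom}}\def\End{\mathrm{End}\,}\def\cHom{\mathcal Hom}

\title[The real Gromov--Witten/stable pairs correspondence]{The real Gromov--Witten/stable pairs correspondence for Calabi--Yau 3-folds}
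\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define integer counts of real stable pairs on a Calabi--Yau 3-fold with a real structure. We prove that their generating series is a rational function and that, after a change of variables, it equals the all-genus real Gromov--Witten series of Georgieva and Zinger. This is the real analogue of the MNOP correspondence. It holds for every curve class, and it expresses real Gromov--Witten invariants through weighted Euler characteristics of real algebraic varieties.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Curves in a Calabi--Yau 3-fold can be counted as maps or as sheaves, and the two counts carry the same information. This was conjectured in \cite{MNOP,PT}, verified for local curves in \cite{BP,OP} and for the quintic in \cite{PP}, and proved in general by Pardon \cite{P2}. For real curves, the count of maps was constructed in all genera by Georgieva and Zinger \cite{GZ1}, and Georgieva and Ionel \cite{GI1,GI2} computed it for local curves. In this article we construct the count of real sheaves and prove that the two real counts agree.
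\medskip

A \textsf{Real Calabi--Yau 3-fold} is a complex 3-manifold $X$ with an anti-holomorphic involution $c$, a holomorphic volume form $\Omega$ satisfying $c^*\Omega=\ov\Omega$, and a spin structure $\s$ on the fixed locus $X^c$, which is oriented by $\Omega$. Every smooth projective 3-fold over $\R$ with trivial canonical bundle admits such data. The pair $(\Omega,\s)$ is a real orientation in the sense of \cite{GZ1}, with trivial line bundle. For projective $X$ and $\beta\in H_2(X;\Z)$ it defines the series
\[
RGW_\beta(u)=\sum_\chi u^{-\chi/2}\deg\,[\ov{\mathcal M}^{\R}_{\beta,\chi}(X)]^{\vir}\in\Q((u)).
\]
Here the domains of the real maps have Euler characteristic $\chi$ and may be disconnected, and no connected component is contracted.

A \textsf{stable pair} is a pure 1-dimensional sheaf $F$ with compact support, together with a section $\O_X\to F$ whose cokernel has finite length. Let $P_n(X,\beta)^\R$ be the real locus of the moduli space of stable pairs of class $\beta$ with $\chi(F)=n$.

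\begin{theorem}[Orientation Theorem]\label{T.or}
The data $(\Omega,\s)$ determine an orientation of the virtual tangent bundle of the space of real stable pairs on $X$. It is continuous in families, and at smooth embedded curves it agrees with the orientation of \cite{GZ1}. If $X$ is projective, the resulting integer
\[
RP_{n,\beta}=\deg\,[P_n(X,\beta)^\R]^\vir
\]
is a deformation invariant. It equals the Euler characteristic of $P_n(X,\beta)^\R$ weighted by a constructible function $\nu$. On the smooth locus, $\nu$ is locally constant with values $\pm1$.
\end{theorem}

Set $RPT_\beta(q)=\sum_nRP_{n,\beta}\,q^n$. Our main result is the following.

\begin{theorem}[Correspondence Theorem]\label{T.main}
Let $X$ be a projective Real Calabi--Yau 3-fold. For every $\beta$, the series $RPT_\beta(q)$ is the Laurent expansion of a rational function invariant under $q\mapsto-1/q$, and
\begin{equation}\label{E.main}
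RGW_\beta(u)=RPT_\beta(q)\qquad\text{for}\quad q=e^{-u/2}.
\end{equation}
More generally, the same holds for the contributions of any compact open set of real 1-cycles in any Real Calabi--Yau 3-fold.
\end{theorem}

The last sentence covers, for example, local del Pezzo surfaces. Evidence for a statement of this kind comes from string theory. Krefl and Walcher \cite{KW} related the real Gopakumar--Vafa numbers \cite{Wa} of local $\P^2$ to Euler characteristics of real moduli spaces; see also \cite{EW}. Espreafico \cite{E} used the expected comparison with Donaldson--Thomas theory to propose the value $\pm2$ for the real Gopakumar--Vafa number of the quintic in genus 6 and degree 5, as a boundary condition for the extended holomorphic anomaly equation. In the Gopakumar--Vafa expansion this number multiplies $(q^{-1}-q)^5$, and Theorem~\ref{T.main} gives the predicted leading term.

\begin{cor}\label{C.quintic}
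For a real quintic 3-fold, the all-genus series of connected real GW invariants of degree $5$ is a rational function of $q=e^{-u/2}$ whose expansion at $q=0$ begins with $\pm2q^{-5}$.
\end{cor}

Virtual classes over $\R$ also arise from Levine's motivic construction \cite{Le}, which has been applied to Hilbert schemes of points \cite{LV}. We do not know of an earlier construction of real stable pairs invariants in nonzero curve classes.
\medskip

The proof has three parts. The first is the orientation. The only factor of the virtual determinant that is not a square is $\det R\Hom(F,F)$. We trivialize it by pushing one copy of $F$ off the other, and we remove the dependence on the push-off using the spin bordism class of a framed link in $X^c$. The construction is in the spirit of Welschinger's spinor states \cite{We}, of the incidence line bundle of Nekrasov and Okounkov \cite{NO}, and of the flag structures used by Joyce and Upmeier \cite{JU}.

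The second part is the calculation of the real stable pairs invariants of local curves. It uses a real version of Behrend's theorem \cite{Be}. The answer matches the formula of Georgieva and Ionel, including their signed Frobenius--Schur indicator, which appears here as a spectral flow.

The third part reduces \eqref{E.main} to local curves. We follow the strategy of Pardon \cite{P2}, which builds on that of Ionel and Parker \cite{IP1}. The regluing of complex structures, the graph trick, the induction on multiplicity and the equivariant test families all come from \cite{P2}. We need versions that preserve $c$ and $\Omega$, and we prove them directly.
\medskip

\noindent{\bf Outline of paper.} Section~\ref{S.back} fixes notation and lists what we use from real GW theory. Sections~\ref{S.vfc} and \ref{S.or} construct the virtual class and its orientation, and prove Theorem~\ref{T.or}. Section~\ref{S.loc} treats local curves and Section~\ref{S.trans} contains the transversality argument. Theorem~\ref{T.main} and Corollary~\ref{C.quintic} are proved in Section~\ref{S.pf}. The appendix sets up stable pairs on non-algebraic 3-folds.

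\section{Background and notation}\label{S.back}

Cohomology of topological spaces is rational \v Cech cohomology, and their dimension is covering dimension. For a partition $\rho$, we write $\rho'$ for its conjugate, $r(\rho)$ for the length of its diagonal, and $h(\square)$ for the hook length of a box.

\subsection{Determinant lines}\label{S.det}
We take the determinant of a complex of real vector spaces to be that of $d+d^*$, acting from the even part to the odd part. It is canonically oriented when the complex is exact. The usual conventions for direct sums and duals differ by signs that depend only on the indices involved.

A \textsf{symmetric curve} is a smooth compact curve $\Si$, possibly disconnected, with an anti-holomorphic involution $c$. It is \textsf{basic} if it is connected or is a \textsf{doublet}, that is, a pair of components exchanged by $c$. Let $K$ be its canonical bundle and $|\Si^c|$ the number of its real circles. For a Real holomorphic bundle $E$ put $\dd(E)=\det R\Gamma(E)^\R$. For any holomorphic bundle put $\bar E=c^*\ov E$ and $E^\tw=E\oplus\bar E$. Then $R\Gamma(E^\tw)^\R=R\Gamma(E)$, so $\dd(E^\tw)$ has a complex orientation.

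Let $W=[W_0\to W_1]$ be a real complex in degrees $0,1$. The differential of $W\oplus W^\vee[-1]$ is an off-diagonal symmetric form on $W_0\oplus W_1^\vee$. It becomes invertible when we add a negative definite form on $W_0$ and a positive definite form on $W_1^\vee$. This gives the \textsf{hyperbolic orientation} of $\det(W\oplus W^\vee[-1])$, which is continuous in $W$ and compatible with exact triangles. If $W$ is complex linear, it is $(-1)^{\chi_\cx(W)}$ times the complex orientation, because $\mathrm{Re}\,z^2$ has one negative eigenvalue.

\subsection{Families and counting theories}
Let $B$ be a real analytic space, possibly singular. A \textsf{family} $\X\to B$ of Real Calabi--Yau 3-folds is a Hausdorff space locally modeled on open subsets of $\cx^3\times B$, with transition maps that are holomorphic on the fibers and analytic in $B$. It carries fiberwise data $c$ and $\Omega$, analytic in $B$, and a spin structure on the vertical tangent bundle of $\X^c$. The fibers need not be compact. We always consider a family together with a smooth map $S\to B$ from an oriented manifold. We call the family \textsf{analytic} if $B$ is a manifold and $S=B$.

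Let $Z_S$ be the space of pairs consisting of a point of $S$ and a $c$-invariant effective compact 1-cycle in the fiber over it. By Barlet's theory \cite{Ba}, $Z_S$ is locally compact and metrizable, and its compact subsets have finite dimension. Let $Z^{\le m}$ consist of the cycles with all multiplicities at most $m$, and $Z^\sm$ of the embedded basic curves with multiplicity one. The subsets
\begin{equation}\label{E.classes}
Z,\qquad Z^{\le m},\qquad Z^\sm,\qquad Z^{\le m-1}\cup mZ^\sm
\end{equation}
are open in every $Z_S$. For the last one, note that a cycle near $mC$ has degree $m$ over $C$. If it has a component of multiplicity $m$, it is therefore $m$ times a deformation of $C$.

\begin{defn}\label{D.theory}
Let $Z'$ be one of the classes \eqref{E.classes} and $R$ a rational vector space. A \textsf{counting theory} on $Z'$ consists of linear maps $\mu_S:H_c^{\dim S}(Z'_S)\to R$, one for each family, such that:
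\begin{enumerate}[(i)]
\item $\mu_S$ is compatible with open embeddings of $\X$ and of $S$, and is unchanged when $\X$ is pulled back by an analytic map $B'\to B$ through which $S$ factors;
\item if $j:S'\hookrightarrow S$ is a closed oriented submanifold and $j_!$ is multiplication by its Thom class, then $\mu_S\circ j_!=\mu_{S'}$.
\end{enumerate}
If $R$ is a ring, we call $\mu$ \textsf{multiplicative} when $\mu_{S_1\times S_2}(\al_1\times\al_2)=\mu_{S_1}(\al_1)\mu_{S_2}(\al_2)$ for the family of disjoint unions $X_{s_1}\sqcup X_{s_2}$.
\end{defn}

We say that $\mu$ \textsf{vanishes near} a cycle if it kills all classes supported in some neighborhood of that cycle.

\subsection{Real GW invariants}\label{S.rgw}
By Gromov compactness, the space of real stable maps to the fibers with $\chi$ bounded below is proper over $Z_S$. The area is bounded on compact subsets of $Z_S$, so no symplectic form is needed. We use the virtual class of \cite{GZ1} in its family version, with the formal properties shared by the standard constructions from Kuranishi charts \cite{FO,P1}. Thus
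\[
GW_S(\al)=\sum_\chi u^{-\chi/2}\int_{[\ov{\mathcal M}^\R_\chi(\X/S)]^\vir}\al
\]
is a counting theory on $Z$. We need two facts about its signs.
\begin{enumerate}[(i)]
\item It is multiplicative. The sign for disjoint unions of domains is computed in \cite{GZ3}. It is $+1$ for the orientation of \cite{GZ1} on a Calabi--Yau 3-fold; cf.\ \cite[\S2.3]{GI1}.
\item If $X=X_1\sqcup\ov X_1$, it is the complex series of $X_1$, with genus $g$ weighted by $\la^{2g-2}$, at $\la=iu$ \cite[Theorem 1.4]{GZ2}.
\end{enumerate}

A \textsf{local model} is the total space of $N=L^\tw$ over a basic curve $\Si$, with a Real holomorphic isomorphism $\det N\cong K$ and a spin structure. Here each component of $\Si$ has genus $g$, and the line bundle $L$ has degree $g-1$ on it. Let $U(1)$ act on $L$ with weight two, so that the action lifts to the spin structure. We obtain analytic families $S^{2l+1}\times_{U(1)}N\to\cx\P^l$.

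Let $\al$ be a compactly supported equivariant class of degree $2l$ on the space of real cycles of degree $d$ in $N$. Suppose that it restricts to $e\,t^l$ at the fixed cycle $d\Si$, where $t$ is the equivariant parameter. A real map to $N$ is a real map $f$ to $\Si$ together with an element of $\ker\del_{f^*L}$. Localization in this linear variable gives
\begin{equation}\label{E.loc}
GW_{\cx\P^l}(\al)=e\cdot RGW_d(N),
\end{equation}
where
\[
RGW_d(N)=\sum_\chi u^{-\chi/2}\int_{[\ov{\mathcal M}^\R_{d,\chi}(\Si)]^\vir}e_{U(1)}(-\mathrm{Ind}\,\del_L).
\]
The orientation induced on the space of maps to $\Si$ is the one defined by the twisted orientation $(L,\Omega,\s)$ of \cite[Definition 2.1]{GI1}. So $RGW_d(N)$ is the local RGW invariant of \cite{GI1,GI2}; see \cite{IP2} for the comparison of virtual classes. The splitting formula of \cite{GI2} leads to the following result.

\begin{theorem}[{\cite[Theorem 1.1]{GI1}}]\label{T.GI}
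If $\Si$ is connected, then
\[
RGW_d(N)=\ep^d\sum_{\rho\vdash d,\ \rho=\rho'}\Big((-1)^{\frac{d-r(\rho)}2}\prod_{\square\in\rho}2\sinh\tfrac{h(\square)u}2\Big)^{g-1}.
\]
\end{theorem}

The sign $\ep$ accounts for the choice of twisted orientation. Taking $d=1$ shows that $\ep$ is the ratio of the GW orientation of $\dd(N)$ at the zero section to the complex orientation of $\dd(L^\tw)$.

\section{VFCs for real stable pairs}\label{S.vfc}

Let $M\to B$ be the real analytic space of real stable pairs in the fibers of a family. Let $I=[\O\to F]$ be the universal complex, and let $\T=R\Hom(I,I)_0[1]$ be the relative virtual tangent complex. By Proposition~\ref{P.app}, the part of $M$ with $\chi(F)$ bounded above is proper over the space of cycles, and $\T^\vee$ is a relative perfect obstruction theory of rank zero. In this section we assume that $\det\T$ is oriented.

\subsection{Charts}\label{S.charts}
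Real analytic spaces have Stein neighborhoods, so Cartan's Theorems A and B hold for them \cite{GMT}. We only pair with compactly supported classes, so we may replace $M$ by a relatively compact open subset. Then $M$ is a closed subspace, with ideal $J$, of an open set $A\subset\R^k\times B$. Write $\Omega_A$ for the relative cotangent bundle restricted to $M$.

Lift the surjection $\Omega_A\to\Omega_{M/B}$ to $\T^\vee$. The cone of the lift is $E^\vee[1]$ for a vector bundle $E$. The obstruction theory is then represented by a map
\[
[E^\vee\to\Omega_A]\longrightarrow[J/J^2\xrightarrow{d}\Omega_A]
\]
which is the identity in degree $0$ and is surjective in degree $-1$. After shrinking $A$, we extend $E$ and lift this surjection to a section $s$ of $E$ that cuts out $M$. We call $(A,E,s)$ a \textsf{chart}. The pullback $A_S$ is an oriented manifold, and the orientation of $\T$ orients $E$. For $\al\in H_c^{\dim S}(Z_S)$ define
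\[
PT_S(\al)=\sum_nq^n\int_{A_S}s^*\mathrm{Th}(E)\cup\al\ \in\Q((q)),
\]
where the $n$th term uses a chart for the pairs with $\chi(F)=n$.

\begin{lemma}\label{L.theory}
This is independent of the charts. If the orientations are natural and compatible with disjoint unions, then $PT$ is a multiplicative counting theory.
\end{lemma}
\begin{proof}
Replacing $(A,E,s)$ by $(A\times\R,E\oplus\R,s\oplus\mathrm{id})$ changes nothing, so it suffices to compare two charts with the same embedding. Their complexes are related by a quasi-isomorphism. After a homotopy it is the identity on $\Omega_A$, and then it identifies $E$ with $E'$. Modulo $J^2$ we have $s'=(1+hd)s$ for a homotopy $h:\Omega_A\to J/J^2$ with $dh=0$. Since $(hd)^2=0$, every section $(1-\tau)s+\tau s'$ generates $J$ near $M$. Hence the two localized Euler classes agree. The remaining statements hold because charts restrict to open sets, pull back under base change, and have products.
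\end{proof}

\subsection{Weighted Euler characteristics}
Below, $\int\nu\,d\chi$ is integration with respect to the compactly supported Euler characteristic.

\begin{prop}\label{P.nu}
Let $M$ be the real locus of a projective scheme over $\R$ with an oriented symmetric obstruction theory. There is a constructible function $\nu:M\to\Z$ with $\deg[M]^\vir=\int_M\nu\,d\chi$. The value $\nu(x)$ depends only on the analytic germ of these data at $x$, and it is multiplicative under products. On the smooth locus, $\nu$ is locally constant with values $\pm1$.
\end{prop}
\begin{proof}
Choose a chart for all of $M$ with $\dim A$ even. The graphs of $s/\tau$, for $\tau>0$, sweep out a subanalytic chain. Its boundary at $\tau=0$ is a cycle in $E|_M$, supported on the real points of the normal cone, whose intersection number with the zero section is $\deg[M]^\vir$.

The symmetry identifies the obstruction sheaf with $\Omega_M$. Lift the surjection $T^*A|_M\to\Omega_M$ to a map $\gamma:T^*A|_M\to E$, and pull the cycle back by the surjection
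\[
\gamma+ds:(T^*A\oplus TA)|_M\to E|_M .
\]
The normal cone is invariant under $ds(TA)$ \cite{BF}. So the result is supported on $\Lambda\times_MTA$, where $\Lambda\subset T^*A$ is the real locus of Behrend's cone. That cone does not depend on $\gamma$ or $s$, and it is Lagrangian \cite[Theorem 4.9]{Be}.

By the Thom isomorphism, our cycle comes from a unique cycle of dimension $\dim A$ on $\Lambda$, with the same intersection number. The orientation of $\T$ identifies its coefficients with the orientation sheaf of $A$. It is therefore a conic Lagrangian cycle, and hence the characteristic cycle of a unique constructible function $\nu$ \cite[\S9.7]{KS}. Kashiwara's index theorem \cite[\S9.5]{KS} gives the formula.

The construction is local. It is unchanged by homotopies of $\gamma$ and $s$, since $\Lambda$ stays fixed. Stabilizing the chart replaces the cycle by its direct image, and a product of charts gives the product of the cycles. Characteristic cycles are compatible with both operations \cite[\S9.4]{KS}. On the smooth locus, the cycle is the conormal bundle up to sign.
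\end{proof}

\section{Orientations}\label{S.or}

For a Real pure 1-dimensional sheaf $F$ with compact support, put $\la(F)=\det R\Hom(F,F)^\R$. The triangle $I\to\O\to F$ filters $\T$ with graded pieces $R\Gamma(F)$, $R\Hom(F,F)[1]$ and $R\Hom(F,\O)[2]$. Serre duality then gives
\begin{equation}\label{E.det}
\det\T=\det(W\oplus W^\vee[-1])\otimes\la(F)^{-1},\qquad W=R\Gamma(F)^\R.
\end{equation}
The first factor has the hyperbolic orientation, so we must orient $\la(F)$.

\subsection{Push-offs}
Let $C$ be the support of $F$. Its real locus $C^c$ is a graph, possibly with isolated vertices. Weighting the edges by the multiplicities of $F$ gives a mod 2 cycle $[F]^c$. A \textsf{push-off} is a compactly supported isotopy $\psi_\tau$ of $X$, commuting with $c$, such that $\psi_0=\mathrm{id}$ and $\psi_1(C)\cap C=\emptyset$.

The set $C\setminus C^c$ has dimension 2 in a 6-manifold, and $C^c$ has dimension at most 1 in a 3-manifold. So a generic equivariant isotopy is a push-off. A generic path of equivariant isotopies consists of push-offs except at finitely many \textsf{crossings}, where an edge of $\psi_1(C^c)$ passes transversally through an edge of $C^c$.

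\begin{lemma}\label{L.push}
A push-off determines an orientation $o_\psi$ of $\la(F)$ with the following properties.
\begin{enumerate}[(a)]
\item It is continuous when $(X,F)$ varies along an analytic arc. It is compatible with open embeddings and disjoint unions. For $X=X_1\sqcup\ov X_1$ it is the complex orientation.
\item If $\psi_\tau$ is a holomorphic flow near the trace of $C$, then $o_\psi$ is obtained by continuity of $\det R\Hom(F,\psi_{\tau*}F)^\R$ from its trivialization at $\tau=1$.
\item At a crossing of edges with multiplicities $m$ and $m'$, it changes by $(-1)^{mm'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textsc{Step 1. (An elliptic model)} Let $U$ be a compact invariant domain whose interior contains $C$ and the support of $\psi$. On $U$, the sheaf $F\otimes C^\infty$ has a finite resolution $(E,a_0)$ by smooth bundles. The map $a_0$ extends to a superconnection $a=a_0+\del+a_2+a_3$ with $a^2=0$, where $a_k$ is a $(0,k)$-form of endomorphisms. The complex $\Omega^{0,*}(\End E)$ with differential $\delta=[a,\cdot]$ computes $R\Hom(F,F)$ \cite{Bl,BSW}. These objects are built from partitions of unity and solutions of linear equations. We can therefore choose them Real, and smooth along an arc.

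Give the interior of $U$ the complete metric $\varrho^{-2}g$, where $g$ is an invariant Hermitian metric and $\varrho$ is an invariant defining function of $\partial U$. Near $\partial U$ the complex $(E,a_0)$ is exact, so $\delta$ has a bounded contracting homotopy of order zero there. Cutting it off retracts the $L^2$ complex onto compactly supported forms. Thus the $L^2$ cohomology is $\mathrm{Ext}^*(F,F)$.

Let $\sigma_\tau$ be the differential induced by $a_0$ on $\Hom(E,\psi_{\tau*}E)$. It is exact outside $C\cap\psi_\tau(C)$. On Real forms with values in this bundle, consider
\[
D_{\tau,T}=\del+\del^*+T(\sigma_\tau+\sigma_\tau^*),\qquad T\ge1,
\]
as an operator from the even part to the odd part. The anticommutator of its two summands has order zero and size $O(T\varrho)$. Hence
\[
D_{\tau,T}^2\ \ge\ T^2(\sigma_\tau+\sigma_\tau^*)^2-O(T\varrho).
\]
So every $D_{\tau,T}$ is Fredholm, and $D_{1,T}$ is invertible for large $T$. The operators $D_{0,1}$ and $\delta+\delta^*$ differ by a term of order zero and size $O(\varrho)$, which is relatively compact. Hodge theory gives $\la(F)=\det(\delta+\delta^*)$. This identification is continuous in families, since both sides are computed by the finite complex of low eigenspaces.

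We define $o_\psi$ by transporting the trivialization of $\det D_{1,T}$ to $\la(F)$. Two resolutions are related by a map with exact cone, and the operator on that cone is invertible for large $T$. So $o_\psi$ is independent of the resolution. It is independent of $U$ by excision for determinant lines \cite[\S7.1]{DK}. Properties (a) and (b) follow from the construction.
\smallskip

\textsc{Step 2. (Crossings)} Along a path of isotopies with one crossing, the family of symbols is invertible except at one point of $X\times\R$. The change of orientation is the mod 2 index of this family. By excision \cite{AS}, it depends only on the class of the germ of the symbol in $KR_c(\cx^3\times\R)=\Z_2$, and it is additive in that class.

At a general point of an edge of multiplicity $m$, the sheaf $F$ has a filtration with $m$ quotients isomorphic to $\O_C$. The class is therefore $mm'$ times the class of two lines passing through each other. Take the lines $\{y=w=0\}$ and $\{x=0,\ w=t\}$ in $\cx^3$. Their $R\Hom$ is $[\R\xrightarrow{t}\R]$ up to shift, and its trivialization changes sign at $t=0$. This proves (c).
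\end{proof}

\subsection{The spin correction}
Let $O\subset X^c$ be open with $\psi_1(O)\cap O=\emptyset$. A link $\ell\subset O$ with a normal framing inherits a spin structure from $\s$, and so has a class $[\ell]\in\Omega_1^{\rm spin}=\Z_2$. Let $\ell'$ be the parallel copy given by the framing, and set
\[
\q_\psi(\ell)=[\ell]+\ell\cdot\psi_{[0,1]}(\ell')\in\Z_2 .
\]

\begin{lemma}\label{L.q}
The number $\q_\psi(\ell)$ depends only on the class of $\ell$ in $H_1(O;\Z_2)$.
\end{lemma}
\begin{proof}
One twist of the framing changes both terms by one, so the framing does not matter. Homologous oriented links bound an oriented surface $G\subset O\times[0,1]$ without closed components. Frame it, and let $G'$ be its parallel copy. The first term is then the same at both ends. So is the second: the solutions of $x=\psi_\tau(x')$ with $x\in G$ and $x'\in G'$ generically form a compact 1-manifold with no boundary at $\tau=0,1$. Thus $\q_\psi$ is a function on $H_1(O;\Z)$. If we add two parallel copies of a knot to $\ell$, all the new terms occur in equal pairs. So $\q_\psi$ descends to $H_1(O;\Z)/2=H_1(O;\Z_2)$.
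\end{proof}

\begin{prop}\label{P.or}
The orientation $(-1)^{\q_\psi([F]^c)}o_\psi$ of $\la(F)$ is independent of $\psi$, and it is continuous in families.
\end{prop}
\begin{proof}
At a crossing, $\q_\psi([F]^c)$ changes by $mm'$. This cancels the sign in Lemma~\ref{L.push}(c).

A real analytic space is locally connected by chains of analytic arcs, so it suffices to prove continuity along an arc. Keep $\psi$ fixed, and let $O$ be a regular neighborhood of $C^c$. A class in $H_1(O;\Z_2)$ is determined by its intersection numbers with small analytic disks transverse to the edges. For a nearby sheaf, such a number is the parity of the intersection number of its cycle with the complexified disk. This is constant. Hence $\q_\psi([F]^c)$ is locally constant, and Lemma~\ref{L.push}(a) applies.
\end{proof}

Through \eqref{E.det} this orients $\T$. All the factors have index zero, so the orientation is compatible with disjoint unions. For $X=X_1\sqcup\ov X_1$, it is $(-1)^{\chi(F|_{X_1})}$ times the complex orientation. In that case
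\begin{equation}\label{E.doublet}
RPT(X)(q)=PT^{\cx}(X_1)(-q^2).
\end{equation}

\subsection{Sheaves on a rank two bundle}\label{S.rank2}
Let $\pi:N\to\Si$ be a Real rank two bundle with $\det N\cong K$, and fix a spin structure on $N^c$. A nowhere vanishing smooth Real section $v$ gives a smooth Real isomorphism $N\cong\O\oplus K$ that respects determinants and takes $v$ to $(1,0)$. We choose $v$ so that, along each real circle, the frame of $K^{-1}\oplus\O\oplus K$ defined by a tangent vector field lifts to the spin structure. Such a $v$ exists along the circles, and it extends over $\Si$ by general position. Linear interpolation of $\del$-operators now gives an analytic family
\begin{equation}\label{E.path}
N_\tau,\qquad N_0=\O\oplus K,\quad N_1=N,\quad\det N_\tau=K.
\end{equation}

A pure 1-dimensional sheaf $F$ of degree $d$ on $N$ is the same as a rank $d$ bundle $V=\pi_*F$ with a commuting Higgs field $\theta:V\to V\otimes N$. Put $\g=\End V$. The Koszul resolution of $F$ gives
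\[
R\Hom(F,F)=R\Gamma(\Si,[\g\to\g\otimes N\to\g\otimes K]).
\]

\begin{lemma}\label{L.koszul}
The orientation of $\la(F)=\dd(\g)\otimes\dd(\g\otimes N)^{-1}\otimes\dd(\g\otimes K)$ is $(-1)^{d|\Si^c|}$ times the one given by \eqref{E.path} and the exact sequence $0\to\g\to\g\otimes N_0\to\g\otimes K\to0$.
\end{lemma}
\begin{proof}
Both orientations are continuous. We may therefore scale $\theta$ to zero and then deform $N$ to $N_0$. There, translation by $\tau v$, cut off far away, is a holomorphic push-off. It turns on the differential $\tau v\wedge$, which for $\tau=1$ gives the exact sequence above. Each real circle, framed by $v$, has the nonbounding spin structure and misses the trace of its parallel copy. So $\q_\psi([F]^c)=d|\Si^c|$, and Lemma~\ref{L.push}(b) applies.
\end{proof}

\subsection{Comparing orientations}
At a smooth embedded symmetric curve $C\subset X$, both moduli spaces have virtual tangent space $R\Gamma(N_C)^\R$.

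\begin{prop}\label{P.compare}
There is a universal sign $\delta_0$ such that the two orientations of $\dd(N_C)$ differ by $\delta_0^{\chi(\O_C)}$.
\end{prop}
\begin{proof}
Both orientations are compatible with disjoint unions. It is therefore enough to show that, for possibly disconnected $C$, their ratio depends only on $\chi(\O_C)$. Write $\equiv$ for equality up to a sign that depends only on $\chi(\O_C)$. This absorbs all signs from reordering, dualizing, and acting by constant matrices.

The deformation to the normal cone, with the forms $\tau^{-2}\Omega$, is a family joining $X$ to $N_C$. Using it and \eqref{E.path}, we may assume that $X=\O\oplus K$. Put $\dd_j=\dd(K^j)$, and let $\varsigma_j$ be the orientation of $\dd_j\otimes\dd_{1-j}$ given by Serre duality. By Lemma~\ref{L.koszul} with $V=\O$, the stable pairs orientation of $\dd(N_C)=\dd_0\otimes\dd_1$ is $\equiv(-1)^{|C^c|}\varsigma_0$.

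The construction of \cite[\S\S3, 5, 6]{GZ1} writes $\dd(N_C)=\dd(TX|_C)\otimes\dd_{-1}^{-1}$, where the second factor comes from the moduli of domains. It orients squares canonically and takes the product of:
\begin{enumerate}[(1)]
\item the orientation of $\dd(TX|_C)\otimes\dd_0$ given by the trivialization of $TX|_C$ that $(\Omega,\s)$ determines;
\item the orientation $\varsigma_{-1}$ of $\dd_{-1}\otimes\dd_2$;
\item the orientation of $\dd_2\otimes\dd_0$ given by the canonical trivialization of $K^2\oplus K^{-1}\oplus K^{-1}$;
\item the sign $(-1)^{|C^c|+\chi(\O_C)}$.
\end{enumerate}
The trivialization in (3) has the natural determinant, and along the real circles it is constant in the frames defined by a tangent vector field. Let $\Psi:K^{-1}\oplus K\cong\O\oplus\O$ be a Real isomorphism with the same two properties. Let $\phi$ be the orientation of $\dd_{-1}\otimes\dd_1$ defined by $\Psi$, and $\phi'$ that of $\dd_0\otimes\dd_2$ defined by $\Psi\otimes K$.

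Up to homotopy, a Real trivialization is determined by its determinant and by the spin structure it induces \cite[Proposition 5.2]{GZ1}. By the choice of $v$, the orientation (1) is therefore $\equiv\phi$. For the same reason, after adding $\O$, the trivialization in (3) agrees up to a constant matrix with the composition
\[
K^2\oplus\O\oplus2K^{-1}\ \cong\ 2K\oplus2K^{-1}\ \cong\ 4\O
\]
of $\Psi\otimes K$ and $2\Psi$. The map $2\Psi$ respects the orientations of squares, so (3) is $\equiv\phi'$.

Since $\det\Psi=1$, the Serre dual of $\Psi$ is $\Psi\otimes K$ up to constant matrices. Naturality of Serre duality gives $\phi\,\phi'\equiv\varsigma_{-1}\varsigma_0$. The product of (1)--(4) is thus $\equiv(-1)^{|C^c|}\varsigma_0$, as required.
\end{proof}

From now on we multiply the orientation of $\T$ by $\delta_0^{\chi(F)}$. This affects neither multiplicativity nor \eqref{E.doublet}.

\begin{proof}[Proof of Theorem~\ref{T.or}]
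Combine Propositions~\ref{P.or} and \ref{P.compare} with Lemma~\ref{L.theory} and Proposition~\ref{P.nu}.
\end{proof}

\section{The local real stable pairs invariants}\label{S.loc}

Let $N=L^\tw$ be a local model. By averaging, the charts can be chosen $U(1)$-equivariant. The Atiyah--Bott formula on $A$ then gives, for $\al$ as in \eqref{E.loc},
\begin{equation}\label{E.locPT}
PT_{\cx\P^l}(\al)=e\cdot RPT_d(N),\qquad RPT_d(N)=\sum_nq^n\int_{[M_{n,d}^{\rm fix}]^\vir}\frac1{e(\T^{\rm mov})}.
\end{equation}

\begin{theorem}\label{T.loc}
The series $RPT_d(N)$ is a rational function invariant under $q\mapsto-1/q$, and it equals $RGW_d(N)$ for $q=e^{-u/2}$.
\end{theorem}
\begin{proof}
Suppose first that $\Si$ is a doublet. The complex GW and stable pairs series of one half, for the anti-diagonal action, both equal $\sum_{\rho\vdash d}\prod_\square(2\sin\frac{h(\square)\la}2)^{2g-2}$, where the stable pairs variable is $-e^{i\la}$ \cite{BP,Mo}. The theorem follows from \eqref{E.doublet} and \S\ref{S.rgw}(ii).

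Now let $\Si$ be connected. We will prove that
\begin{equation}\label{E.PTloc}
RPT_d(N)=\ep^d\sum_{\rho\vdash d,\ \rho=\rho'}\Big((-1)^{\frac{d-r(\rho)}2}\prod_{\square\in\rho}\big(q^{-h(\square)}-q^{h(\square)}\big)\Big)^{g-1}.
\end{equation}
This matches Theorem~\ref{T.GI}. It is invariant under $q\mapsto-1/q$ because the even hooks of a self-conjugate partition come in pairs.
\smallskip

\textsc{Step 1. (The fixed loci)} For a bundle $V$, let $\HH(V)=V\oplus(V^\vee\otimes K)$, with its $K$-valued symplectic form. In the notation of \S\ref{S.rank2}, we have $\T=R\Gamma(\Si,\mathcal T)$, where
\begin{equation}\label{E.adhm}
\mathcal T=[\,\g\to(\g\otimes N)\oplus\HH(V)\to\g\otimes K\,]
\end{equation}
is the self-dual ADHM complex in degrees $-1,0,1$ \cite{Di}. Its terms give the decomposition \eqref{E.det}.

The fixed points of the anti-diagonal circle on $\mathrm{Hilb}^d(\cx^2)$ are the monomial ideals $I_\rho$, and none of their tangent weights vanish. So a fixed pair has general fiber $I_\rho$ for some $\rho$, and reality forces $\rho=\rho'$. Let $M_\rho$ be the corresponding part of the fixed locus. It has a distinguished point $x_\rho$, given by the structure sheaf of the monomial thickening of $\Si$. For this pair
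\[
V=V^\rho=\bigoplus_{(i,j)\in\rho}L^{-i}\otimes\bar L^{-j},\qquad n_\rho:=\chi(V^\rho)=(1-g)\sum_\square h(\square).
\]
At any other point of $M_\rho$ we have $V^\rho\subset V$. The quotient defines an invariant effective divisor of degree $n-n_\rho$, whose points we call \textsf{base points}.

Orient $\T^{\rm mov}$ by the complex structure for which all weights are positive. This induces an orientation of $\T^{\rm fix}$. The ranks of $\T$ in weights $k$ and $-k$ are equal by reality and opposite by Serre duality, so they vanish. Hence the contribution of $M_\rho$ is the degree of its virtual class. By Proposition~\ref{P.nu} it equals $\int_{M_\rho}\nu\,q^n\,d\chi$. Let $\ep_\rho=\pm1$ be the contribution of the isolated point $x_\rho$.
\smallskip

\textsc{Step 2. (Factorization)} Away from its base points a fixed pair has no fixed deformations, and $\mathcal T^{\rm fix}$ is exact. Thus the germ of $M_\rho$, with its symmetric obstruction theory, is a product over the real base points and the conjugate pairs of base points. Each factor depends only on the restriction of the data to a small disk. In a suitable coordinate and trivialization of $L$, these data are standard and invariant under translation.

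It follows that the pushforward of $\nu$ to the space of invariant divisors is locally constant on the stratum of divisors of each given type. A component of a stratum whose divisors contain a real point carries a circle action without fixed points, which rotates the real points. Such a component has Euler characteristic zero. So only pairs without real base points contribute.

Let $x$ be such a pair, with base points $p_j$ and $c(p_j)$ of multiplicities $\ell_j$. The complexes \eqref{E.adhm} for $x$ and $x_\rho$ agree away from these points. Hence
\[
\det\T_x=\det\T_{x_\rho}\otimes\bigotimes_j{\det}_\R\,\Delta_j ,
\]
where $\Delta_j$ is a virtual complex representation of $U(1)$ determined by the germ of $x$ at $p_j$. We compare each of our orientations with the complex orientation of $\Delta_j$.
\begin{itemize}
\item The hyperbolic orientation contributes $(-1)^{\ell_j}$, by \S\ref{S.det}.
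\item The orientation in Lemma~\ref{L.koszul} contributes $+1$, since the path \eqref{E.path} can be taken constant near the base points.
\item The orientation of $\T^{\rm mov}$ contributes $-1$ for each negative weight of $\Delta_j$.
\end{itemize}
So the orientation of $\T^{\rm fix}_x$ is $\ep_\rho$ times a product of orientations that depend only on the germs at the $p_j$. The surface $(\Si\setminus\Si^c)/c$ has Euler characteristic $1-g$. We conclude that
\[
\int_{M_\rho}\nu\,q^n\,d\chi=\ep_\rho\,q^{n_\rho}A_\rho(q^2)^{1-g}
\]
for a series $A_\rho$ with constant term $1$ that depends only on $\rho$.

The same argument applies to the doublet of $\O(-1)\oplus\O(-1)\to\P^1$, and gives $\pm q^{2\sum h}A_\rho(q^2)^2$. The contribution of $\rho$ to the complex series of this 3-fold is $\pm y^{\sum h}\prod_\square(1-(-y)^{h(\square)})^{-2}$ \cite{Mo}. Setting $y=-q^2$, as in \eqref{E.doublet}, we find
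\[
A_\rho(q^2)=\prod_\square\big(1-q^{2h(\square)}\big)^{-1}.
\]
It remains to show that $\ep_\rho=\ep^d(-1)^{(g-1)(d-r)/2}$, where $r=r(\rho)$.
\smallskip

\textsc{Step 3. (The sign as a spectral flow)} Let $T$ be a Real holomorphic bundle with a $K$-valued symplectic form. Then $H^1(T)=H^0(T)^\vee$, so a positive definite form on $H^0(T)^\R$ defines an orientation $o_+(T)$ of $\dd(T)$. It is compatible with orthogonal sums, but it is not continuous in $T$. The hyperbolic orientation of $\dd(\HH(V))$, which is continuous in $V$, equals $(-1)^{h^0(V)}o_+$.

Let $E$ be a Real orthogonal bundle. Define $\kappa(E)\in\Z_2$ by requiring that transport along \eqref{E.path} take $o_+(E\otimes N_0)$ to $(-1)^{\kappa(E)}o_+(E\otimes N)$. Note that $E\otimes N_0=\HH(E)$ and that $\kappa$ is additive.

At $x_\rho$, the complex \eqref{E.adhm} is associated with a complex of representations of $(\cx^*)^2$. It therefore splits, and we get an isomorphism of Real symplectic bundles
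\[
(\g\otimes N)\oplus\HH(V)\cong T_\rho\oplus\HH(\g),
\]
where $T_\rho$ is its cohomology. With the orientation $o_+(T_\rho)$, the point $x_\rho$ would contribute $+1$, because an invariant positive form is an equivariant isomorphism $H^0\to H^1$. Lemma~\ref{L.koszul} now gives
\begin{equation}\label{E.sign}
\ep_\rho=\eta^d\,(-1)^{h^0(V)+\kappa(\g)},
\end{equation}
where the sign $\eta$ is independent of $d$ and $\rho$. The factor $\eta^d$ collects $(-1)^{d|\Si^c|}$, $\delta_0^{n_\rho}$, and the signs from reordering or negating summands. The latter are products of the parities of $\chi(V)$ and $\chi(\g)$, and both of these are congruent to $d(1-g)$.
\smallskip

\textsc{Step 4. (Calculation of $\kappa$)} We use three cases. All equalities below are mod 2.
\begin{enumerate}[(a)]
\item Suppose $E$ has a Real orthogonal endomorphism of square $-1$. Then $o_+$ is the associated complex orientation, so $\kappa(E)=0$.
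\item Suppose $E=E_1^\tw$ with $E_1$ orthogonal. Then $(-1)^{h^0(E_1\otimes N_\tau)}o_+$ is the complex orientation. Serre duality gives $h^0(E_1\otimes N)=\chi(E_1\otimes L)=0$ and $h^0(E_1\otimes N_0)=\chi(E_1)$. So $\kappa(E)=(1-g)\,\mathrm{rk}\,E_1$.
\item Suppose $E=E_1\oplus E_1^\vee$ with $E_1$ Real and isotropic. Then $E\otimes N_\tau=\HH(E_1\otimes N_\tau)$, and $h^0(E_1\otimes N)=2h^0(E_1\otimes L)$. So $\kappa(E)=h^0(E_1)+h^0(E_1\otimes K)$.
\end{enumerate}
Decompose $V=\bigoplus_kV_k$ according to the content $k=i-j$. Then $V_{-k}=\bar V_k$ and $V_0\cong\bigoplus_{0\le j<r}K^{-j}$. The moving part of $\g$ falls under (a). The fixed part is
\[
\O^{\oplus r}\ \oplus\bigoplus_{0\le i<j<r}(K^{i-j}\oplus K^{j-i})\ \oplus\ \bigoplus_{k>0}(\End V_k)^\tw .
\]
By (b), the last sum contributes $(1-g)\sum_{k>0}\mathrm{rk}\,V_k=(1-g)(d-r)/2$. By (c), the contribution of the middle sum telescopes in $i$ to
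\[
\sum_{j<r}\big(h^0(K^{-j})+h^0(\O)\big)=h^0(V)+r .
\]
Therefore
\[
h^0(V)+\kappa(\g)=r\,(1+\kappa(\O))+(1-g)(d-r)/2 .
\]
Since $r=d$ mod 2, formula \eqref{E.sign} becomes $\ep_\rho=\ep_\square^{\,d}(-1)^{(g-1)(d-r)/2}$, where $\ep_\square$ is the sign for $d=1$. Finally, $\ep_\square=\ep$ because the two orientations of $\dd(N)$ agree. This proves \eqref{E.PTloc}.
\end{proof}

\section{Perturbations and transversality}\label{S.trans}

The aim of this section is the following vanishing criterion.

\begin{prop}\label{P.reduce}
Let $\mu$ be a counting theory on $Z'$. Suppose that, in every analytic family, $\mu$ vanishes near each cycle of $Z'$ with smooth support. Then $\mu=0$ on every analytic family.
\end{prop}

\subsection{Regluing}
Let $(w,x,y)$ be fiberwise holomorphic coordinates over an open subset of the base, in which $\Omega=dw\wedge dx\wedge dy$. A \textsf{box} is a set
\[
Q=\{|w|\le2\epsilon,\ |x|^2+|y|^2\le\delta^2\}\qquad\text{with}\quad Q\cap c(Q)=\emptyset .
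\]
Its \textsf{side} is the subset $|x|^2+|y|^2=\delta^2$. A curve \textsf{crosses} $Q$ if it meets $Q$ and misses the side. Its part in $Q$ is then a branched cover of the $w$-disk. A curve crosses a small box around any of its smooth non-real points: choose coordinates in which it is $x=y=0$, and integrate the density of $\Omega$ in $x$.

Let $\mathcal G$ be the Banach space of functions $G(w,x,y')$ that are holomorphic on $\{\epsilon/2<|w|<3\epsilon,\ |x|^2+|y'|^2<4\delta^2\}$ and continuous on its closure. Let $\zeta(|w|)$ be a cutoff equal to $0$ near $\epsilon$ and to $1$ near $2\epsilon$. For small $G$, the equations
\[
x'=x+\zeta\,\partial_{y'}G,\qquad y=y'+\zeta\,\partial_xG
\]
define an embedding $\Phi(w,x,y)=(w,x',y')$ of $Q\cap\{|w|\ge\epsilon\}$ into $\cx^3$. Near $|w|=\epsilon$ and $|w|=2\epsilon$, it is holomorphic and preserves the volume form.

Remove the sides of $Q$ and $c(Q)$. Replace the complex structure and $\Omega$ on $Q\cap\{|w|\ge\epsilon\}$ by their pullbacks under $\Phi$, and make the conjugate change on $c(Q)$. The result is again a Real Calabi--Yau 3-fold, which we call the \textsf{regluing} by $G$. Its transition maps are analytic in $G$.

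Consider a smooth family over $S$, reglued in disjoint boxes $Q_i$ and their conjugates by functions $G_i^0(s)+\la_i(s)G_i$, where the $\la_i$ are real. Call a cycle \textsf{controlled} if each of its components, or the conjugate of that component, crosses a box with $\la_i(s)\ne0$.

\begin{lemma}\label{L.trans}
For generic $(G_i)$, the space of controlled cycles has dimension at most $\dim S$. Those with singular support lie in a countable union of compact sets of dimension less than $\dim S$.
\end{lemma}
\begin{proof}
Let $f:C\to X$ be the normalization of the support of a controlled cycle, and let $D$ be an invariant effective divisor on $C$. We claim that $H^1(f^*TX(-D))^\R$ is spanned by variations of the $G_i$ together with variations of the complex structure of $C$ away from $D$.

Suppose that $\xi\in H^0(f^*T^*X\otimes K_C(D))^\R$ annihilates all of these. The variations of $C$ give $\xi\circ df=0$. In a box with $\la_i\ne0$, choose a circle $|w|=\epsilon'$ close to $|w|=2\epsilon$, over which $f$ is an embedded unramified cover that misses $D$. A variation $\dot G$ changes the gluing map by a nonzero multiple of the fiberwise Hamiltonian vector field $v_{\dot G}$. This field is a \v Cech cocycle along the chosen circle. Using both $\dot G$ and $\sqrt{-1}\,\dot G$, we get
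\[
\oint_{|w|=\epsilon'}\ \sum_{\text{sheets}}\xi(v_{\dot G})=0 .
\]
Take $\dot G=w^kp(x,y')$, with $k\in\Z$ and $p$ a polynomial. Then $\sum\xi(v_p)=0$ at every point of the circle. The differentials of $p$ at distinct points are arbitrary, so $\xi$ kills $\ker dw$ on each sheet. It also kills the image of $df$, so $\xi=0$ over the circle. By analytic continuation and reality, $\xi=0$ on $C$. This proves the claim.

The claim shows that the universal space of controlled simple real maps is cut out transversally. It shows the same for the loci defined by conditions $f(x_1)=f(x_2)$ or $df(x)=0$. By the Sard--Smale theorem \cite{MS}, for generic $(G_i)$ the simple real maps of each topological type form a manifold of dimension $\dim S$.

A double point formed by two real points, or by a conjugate pair, occurs in codimension $3-2=1$. All other double points, and all critical points, occur in codimension at least $2$. There are countably many topological types and choices of multiplicities. The lemma follows from the sum theorem for the dimension of a countable union of closed sets.
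\end{proof}

\subsection{Proof of Proposition~\ref{P.reduce}}
Let $\X\to B$ be an analytic family, and let $\al\in H_c^{\dim B}(Z'_B)$ be supported in a compact set $\mathcal K$.
\smallskip

\textsc{Step 1. (Choice of boxes)} By compactness, there are boxes $Q'_1,\dots,Q'_l$ and compact sets $\mathcal K'_j\subset\mathcal K$ with two properties:
\begin{enumerate}[(i)]
\item for $z\in\mathcal K_j'$, the box $Q_j'$ is defined in the fiber containing $z$, and $z$ misses its side;
\item every component of every $z\in\mathcal K$ crosses some $Q'_j$ with $z\in\mathcal K'_j$.
\end{enumerate}
We replace the boxes, one at a time, by finitely many slices $\{w=\text{const}\}$, each with its own compact set of cycles. Suppose this has been done for the boxes before $Q_j'$. A cycle $z$ meets the slices assigned to it, and their conjugates, in at most $m_0$ points, where $m_0$ is independent of $z$. Take $m_0+1$ distinct slices of $Q'_j$. For each $z\in\mathcal K'_j$, at least one of them avoids these points. This is an open condition on $z$. Shrink the resulting open cover of $\mathcal K'_j$ to a compact cover.

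Now thicken all the slices to thin boxes. We obtain boxes $Q_1,\dots,Q_k$ and compact sets $\mathcal K_i$ that satisfy (i), (ii) and
\begin{enumerate}
\item[(iii)] if $z\in\mathcal K_i\cap\mathcal K_j$ with $i\ne j$, then $z$ misses $Q_i\cap(Q_j\cup cQ_j)$.
\end{enumerate}
Choose continuous functions $e_i:Z_B\to\R$, positive on $\mathcal K_i$, such that (i) and (iii) still hold for the sets $\mathcal K\cap\{e_i\ge0\}$.
\smallskip

\textsc{Step 2. (The perturbed family)} Let $Y=\{(r^+,r^-)\in\R^2:r^+r^-=0\}$. Map $\R$ to $Y$ by $m\mapsto(\varphi(m),\varphi(-m))$, where $\varphi(m)=e^{-1/m}$ for $m>0$ and $\varphi(m)=0$ otherwise. This map is smooth, and it is analytic for $m\ne0$.

At a point $(b,r,t)\in B\times Y^k\times\R^p$, call $Q_i$ \textsf{active} if $r_i^-=0$. This is a closed condition, and $r_i^+$ vanishes identically where it fails. Let $\widehat B$ be the open set where all active boxes are defined over $b$ and $t$ is sufficiently small. Pull $\X$ back to $\widehat B$. Remove the sides of the active boxes and of their conjugates, and all pairwise intersections of these boxes. Then reglue each active $Q_i$ by
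\[
r_i^+\,|t|^2\,G_i .
\]
The result is a family over $\widehat B$. Let $S\subset B\times\R^k\times\R^p$ be the preimage of $\widehat B$, and put $S_0=S\cap\{t=0\}$.

Over $S_0$, the new family is an open subset of the pullback of $\X$. Multiply $\al$ by the pullback of the Thom class of $\R^k$ under $(z,m)\mapsto m-e(z)$. On $Z_B'\times\R^k$, this class is cohomologous to the one obtained with $e=0$. By Definition~\ref{D.theory}(ii), $\mu$ takes the value $\mu_B(\al)$ on it. It is supported on the graph of $e|_{\mathcal K}$, which lies in $Z'_{S_0}$ by (i) and (iii) of Step 1. Multiplying further by the Thom class of $S_0\subset S$, we obtain a class $\tilde\al$ supported on this graph, with
\[
\mu_S(\tilde\al)=\mu_B(\al).
\]

\textsc{Step 3. (Dimension count)} By (ii) of Step 1, the graph has a neighborhood $O\subset Z'_S$ in which every cycle with $t\ne0$ is controlled. If $O$ is small, the dimension of $O\cap\{t=0\}$ has a bound independent of $p$ and of the $G_i$. Choose $p$ so large that this bound is less than $\dim S$. Then choose the $G_i$ so that Lemma~\ref{L.trans} holds for $S\setminus S_0$ and for each of its hypersurfaces $m_i=0$. Thus $\dim O\le\dim S$.

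Let $O'\subset O$ be the open set of cycles near which $\mu$ vanishes. The family is analytic where all $m_i\ne0$. By hypothesis, a cycle in $O\setminus O'$ therefore has singular support or lies over some hypersurface $m_i=0$. Hence $\dim(O\setminus O')<\dim S$, and the map
\[
H_c^{\dim S}(O')\to H_c^{\dim S}(O)
\]
is onto. Since $\dim O'\le\dim S$, the Mayer--Vietoris sequence shows that $H_c^{\dim S}(O')$ is spanned by classes with arbitrarily small support. So $\mu_S(\tilde\al)=0$.\qed

\section{Proof of the Correspondence Theorem \ref{T.main}}\label{S.pf}

Let $\Gamma\subset\Q((q))\times\Q((u))$ be the subring of pairs $(f(q),f(e^{-u/2}))$, where $f\in\Q(q)$ is invariant under $q\mapsto-1/q$. Let $R$ be the quotient vector space, and let $\mu$ be the counting theory $(PT,GW)$ with values in $R$. We prove that $\mu=0$ on every analytic family. Theorem~\ref{T.main} is the case in which the base is a point and $\al$ is the characteristic function of a compact open set of cycles.

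Every compact set of cycles lies in some $Z^{\le m}$, and we argue by induction on $m$. For $m=0$ there is only the empty cycle, which contributes $(1,1)\in\Gamma$. Assume that $\mu=0$ on $Z^{\le m-1}$, and put
\[
Z'=Z^{\le m-1}\cup mZ^\sm .
\]
The pairs $\O\to\O_C$ define a $\Q$-valued counting theory on $Z^\sm$. Composing it with restriction to the closed subset $mZ^\sm\subset Z'$ gives a counting theory $\mu^\sm$ on $Z'$.
\smallskip

\textsc{Step 1. (Good families)} Let $C$ be a basic curve in a fiber of an analytic family over $B$. Call the family \textsf{good} at $C$ if $TB$ surjects onto $H^1(N_C)^\R$ and $\dim Z_B\le\dim B$ near $mC$.

Near $C$, every analytic family is the restriction of a good one. To see this, choose a box that $C$ crosses and reglue it by
\[
\sum_jt_jG^j+|t|^2G,\qquad t\in\R^p .
\]
By the proof of Lemma~\ref{L.trans}, we can choose the $G^j$ to span $H^1(N_C)^\R$. Taking $p$ large gives the dimension bound over $t=0$. A generic $G$ gives it over $t\ne0$.

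In a good family, $mC$ has a neighborhood $O$ for which $O^\sm=O\cap mZ^\sm$ is a ball of dimension $b=\dim B$. There is an exact sequence
\[
H_c^b(O\setminus O^\sm)\to H_c^b(O)\to H_c^b(O^\sm)=\Q\to0 ,
\]
and $\mu^\sm$ is the second map up to sign. By induction, $\mu$ kills the first term. Hence $\mu=\gamma\,\mu^\sm$ on $O$ for a unique $\gamma\in R$.
\smallskip

\textsc{Step 2. (Invariance of $\gamma$)} Given $C\subset X$, fix one good regluing family of $X$, with base $T$, and let $\gamma(X,C)$ be its constant. Let $B$ be the base of any analytic family containing $X$. The box extends to nearby fibers, which gives a family over $B\times T$. Embed this in a good family. Definition~\ref{D.theory}(ii), applied first to $T$ and then to $B$, shows that
\begin{equation}\label{E.gamma}
\mu=\gamma(X,C)\,\mu^\sm\quad\text{near $mC$, in every analytic family.}
\end{equation}

A family that is good at $C$ is good at nearby curves. So $\gamma$ is locally constant on $Z^\sm$ in analytic families. By restriction to analytic arcs, the same holds in all families. Thus $\mu-\gamma\,\mu^\sm$ is a counting theory on $Z'$. In analytic families it vanishes near every cycle, by \eqref{E.gamma} and the induction hypothesis. Proposition~\ref{P.reduce} gives
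\begin{equation}\label{E.global}
\mu=\gamma\,\mu^\sm\quad\text{on $Z'$, in every analytic family.}
\end{equation}

\textsc{Step 3. (Vanishing of $\gamma$)} We first join $(X,C)$ to a local model. Take a line bundle $L$ of degree $g-1$ on each component of $C$. The Real line bundles $\det L^\tw$ and $K$ have the same degree and have orientable real parts, so they are smoothly isomorphic \cite[\S2.2]{GI1}. Their $\del$-operators differ by an invariant $(0,1)$-form. Adding half of this form to $\del_L$ makes the isomorphism holomorphic. The deformation to the normal cone and two paths \eqref{E.path} now join $X$ to $N_C$, then to $\O\oplus K$, and then to $N=L^\tw$. So $\gamma(X,C)=\gamma(N,C)$.

A real cycle of degree $m$ in $N$ meets each fiber $L\oplus\bar L$ in $m$ points $(x_i,y_i)$. The power sums of the $x_i$ define an equivariant map from these cycles to
\[
\mathbb V=\bigoplus_{j=1}^mH^0(L^j).
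\]
If all the $x_i$ vanish identically, then so do the $y_i$, by reality. So the preimage of $0$ is the single cycle $mC$. Let $\al$ be the pullback of the equivariant Thom class of $\mathbb V$, and let $l=\dim_\cx\mathbb V$. Then $\al$ has compact support. It restricts to $e\,t^l$ at $mC$, and $e\ne0$ because $\mathbb V$ has no zero weights.

Consider the family over $\cx\P^l$. By \eqref{E.loc}, \eqref{E.locPT} and Theorem~\ref{T.loc}, we have $\mu(\al)=0$. All cycles of degree $m$ lie in $Z'$. Those in $mZ^\sm$ are multiples of sections, and they form a connected space, on which $\gamma=\gamma(N,C)$. Localization on the space of sections gives $\mu^\sm(\al)=\pm e$. By \eqref{E.global}, $\gamma(N,C)=0$.
\smallskip

\textsc{Step 4. (Conclusion)} By \eqref{E.gamma} and the induction hypothesis, $\mu$ vanishes near $m'C$ for every basic curve $C$ and every $m'\le m$. A cycle in $Z^{\le m}$ with smooth support has the form $\sum_{j=1}^km_jC_j$, where the $C_j$ are disjoint basic curves. Choose disjoint invariant neighborhoods of them in $\X$. Their union is the restriction to the diagonal of a family of disjoint unions over $B^k$.

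Both $PT$ and $GW$ are multiplicative, and $\Gamma$ is a ring. By the K\"unneth formula, $\mu$ vanishes near the product cycle over $B^k$. By Definition~\ref{D.theory}(ii), it then vanishes near $\sum m_jC_j$. Proposition~\ref{P.reduce} gives $\mu=0$ on $Z^{\le m}$. This completes the induction and the proof of Theorem~\ref{T.main}.\qed

\begin{proof}[Proof of Corollary~\ref{C.quintic}]
A curve $C$ of degree $d$ in $\P^4$ satisfies $\chi(\O_C)\ge1-\binom{d-1}2$, with equality exactly for plane curves. A smooth quintic $X$ contains no plane, so each plane meets it in one plane quintic. Hence $P_n(X,5)$ is empty for $n<-5$, and $P_{-5}(X,5)$ is the Grassmannian of planes in $\P^4$. Its real locus is connected and has Euler characteristic $2$. By Theorem~\ref{T.or}, $RPT_5=\pm2q^{-5}+O(q^{-4})$.

Doublets have even degree, so the connected series is the coefficient of $z^5$ in $\log(1+\sum_dRGW_dz^d)$. By Theorem~\ref{T.main}, it differs from $RPT_5$ by products of series $RPT_d$ with $d<5$. The bound above shows that these products are $O(q^{-1})$.
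\end{proof}

\appendix
\section{Stable pairs in analytic families}

The foundations in \cite{PT,HT} are written for projective families. As remarked in \cite{P2}, one expects them to carry over to complex manifolds. We give the argument for the statements that we use.

\begin{prop}\label{P.app}
For a family $\X\to B$, the real stable pairs form a Hausdorff real analytic space $M$ with a universal pair. The subset $\chi(F)\le n$ is proper over the space of cycles. There is a relative perfect obstruction theory $\T^\vee\to\tau_{\ge-1}\mathbb L_{M/B}$, compatible with base change and with open embeddings.
\end{prop}
\begin{proof}
The first two statements are local on the space of cycles. For them we complexify $B$ and take fixed loci at the end.
\smallskip

\textsc{Step 1. (Existence)} Given a pair, choose a relative divisor $D$ on a neighborhood of its support, made of small hypersurfaces transverse to all components of the support. After passing to a multiple of $D$, the sheaf $F(D)$ is globally generated and has no $H^1$. Put $k=h^0(F(D))$.

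Nearby pairs, together with a basis of $H^0(F(D))$, form a locally closed subspace of the product of $\cx^k$ with the relative Douady space of quotients of $\O(-D)^k$ \cite{Po}. The closed condition is that the section, viewed in $H^0(F(D))=\cx^k$, vanish along $D$. Stable pairs have no automorphisms, so $GL_k$ acts freely. Local slices represent the moduli functor, and they glue.
\smallskip

\textsc{Step 2. (Properness)} Over a small open set $O$ of the cycle space, the multiplicities are bounded by some $m$. By purity, the sheaves $F$ with cycle in $O$ are modules on the fibers of the $m$th infinitesimal neighborhood of the universal support. This neighborhood is proper over $O$ with 1-dimensional fibers, and $D$ is relatively ample on it. It therefore embeds in $\P^a\times O$ for some $a$.

Thus the pairs with a given Hilbert polynomial form a closed subset of the product of $O$ with the projective moduli space of stable pairs on $\P^a$ \cite[\S1]{PT}. This gives properness, the Hausdorff property, and a lower bound for $\chi(F)$.
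\smallskip

\textsc{Step 3. (Pairs and complexes)} We check the local form of \cite[Theorem 2.7]{PT}. Let $I$ be a deformation of $I_0=[\O\to F_0]$ over an Artinian base, with trivialized determinant. Away from the support of $F_0$ we have $I=\det I=\O$. Away from the finite support of the cokernel of the section, $I$ is locally the cokernel of a map $\O^j\to\O^{j+1}$. The maximal minors extend the previous identification to a map $I\to\O$ there.

The complex $I_0^\vee$ has cohomology $\O$ in degree $0$ and the pure sheaf $\mathcal Ext^2(F_0,\O)$ in degree $1$. So its local cohomology at a point vanishes in degrees $\le1$. The same then holds for $I^\vee$, and the map $I\to\O$ extends uniquely over the remaining points. Its cone has derived restriction $F_0$, so it is a flat deformation of $F_0$. Hence the deformations of the pair are those of the complex with trivialized determinant.
\smallskip

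\textsc{Step 4. (The obstruction theory)} The complex $R\cHom(I,I)_0$ has proper support, so $\T$ is perfect. This complex of sheaves has no cohomology in degrees $\le0$ \cite[\S1]{PT}. By Serre duality, $\T$ has amplitude $[0,1]$ and rank zero.

Embed $M$ in $A$ with ideal $J$, as in \S\ref{S.charts}. On an acyclic cover of a neighborhood of the support, represent $I$ by local free complexes and a twisting cochain $a$, so that $\check\delta a+a\cdot a=0$ \cite{OTT}. Lift the matrix entries of $a$ to $\tilde a$ over $A$. Then
\[
\big(\check\delta\tilde a+\tilde a\cdot\tilde a,\ d_{A/B}\,\tilde a\big)
\]
is a cocycle with values in $R\cHom(I,I)\otimes[J/J^2\to\Omega_A]$. Its class is independent of the choices, and in the algebraic case it is the truncated Atiyah class of \cite{HT}. Its traceless part defines the required morphism.

Contracting this cocycle with a tangent vector gives the first order deformation of $a$. Contracting it with the class of a small extension of Artinian rings gives the obstruction to lifting $a$. The traces of these classes govern the deformations of $\det I$. By Step 3 and the criterion of \cite[\S4]{BF}, the morphism is an obstruction theory. The construction commutes with base change and with restriction.
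\end{proof}

\end{document}
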